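\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}

\title[Harmonic maps from sub-Riemannian manifolds]{Lipschitz regularity of harmonic maps from sub-Riemannian manifolds into $CAT(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}

\begin{document}

\begin{abstract}
In 1993, Korevaar and Schoen proved that harmonic maps from Riemannian domains into $CAT(0)$ spaces are locally Lipschitz. In 1998, Jost and Xu introduced harmonic maps for systems of H\"ormander vector fields. For such domains and $CAT(0)$ targets, H\"older continuity was obtained by Gui, Jost and Li-Jost, and Lipschitz continuity was obtained by Assimos, Gui and Jost when the domain is a Heisenberg group.

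We prove that harmonic maps are locally Lipschitz in the Carnot--Carath\'eodory distance for every H\"ormander system, of any step, and every $CAT(0)$ target, with an estimate independent of the target. We also prove the space-time Lipschitz continuity of the corresponding heat flow, the Lipschitz continuity of continuous harmonic maps into $CAT(\kappa)$ spaces, and Liouville theorems on all Carnot groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gromov and Schoen \cite{GS92} brought harmonic maps into singular spaces to bear on rigidity problems. The basic regularity result of the subject is the following.

\begin{theorem}[Korevaar--Schoen \cite{KS93}]\label{thm-KS}
An energy minimizing map from a Riemannian domain into a $CAT(0)$ space is locally Lipschitz continuous.
\end{theorem}

Much work has gone into allowing other domains. After the H\"older estimates of Jost \cite{Jost97} and Lin \cite{Lin97}, Theorem \ref{thm-KS} was extended to Alexandrov spaces by Zhang and Zhu \cite{ZZ18}, and to $RCD(K,N)$ spaces by Mondino and Semola \cite{MS22} and by Gigli \cite{Gig23}. See \cite{Gen26,HW26} for recent refinements. For the heat flow, following work of Lin, Segatti, Sire and Wang \cite{LSSW26}, Zhang and Zhu \cite{ZZ26} proved Lipschitz continuity in space and time. A second proof was given in \cite{LW26}, and $RCD$ domains were treated in \cite{HZZ26}.

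In all these Lipschitz estimates, the domain has a local lower Ricci bound. A sub-Riemannian manifold that is not Riemannian has no such bound, even in the synthetic sense \cite{RiS23}. This paper extends Theorem \ref{thm-KS} to all sub-Riemannian domains.

\subsection{Subelliptic harmonic maps into $CAT(0)$ spaces}
Let $\Omega\subset\mathbb R^n$ be a connected open set, and let $\mu$ be a measure with a smooth positive density. Let $X=(X_1,\dots,X_m)$ be smooth vector fields on $\Omega$ satisfying \emph{H\"ormander's condition}: together with their iterated brackets, they span $\mathbb R^n$ at every point. Every sub-Riemannian manifold is locally of this form. The fields need not be linearly independent, and no equiregularity is assumed. We denote by $d_X$ the Carnot--Carath\'eodory distance, and by
$$\Delta_X:=\sum_{i=1}^m\big(X_i^2+({\rm div}_\mu X_i)X_i\big)$$
the sub-Laplacian. \emph{Lipschitz continuity on $\Omega$ always refers to $d_X$.}

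Let $u$ be a map from $\Omega$ to a metric space $(Y,d_Y)$, and let $\Phi^i_t$ be the flow of $X_i$. We work with the directional energies of Korevaar and Schoen:
\begin{equation}\label{equ-1.1}
|X_iu|:=\lim_{t\to0^+}\frac{d_Y(u\circ\Phi^i_t,u)}{t},\qquad e_u:=\sum_{i=1}^m|X_iu|^2,\qquad E[u]:=\int_\Omega e_u\dd\mu .
\end{equation}
The associated Sobolev space $W^{1,2}_X(\Omega,Y)$ is described in Sect.~2. A map $u\in W^{1,2}_{X,\loc}(\Omega,Y)$ is called \emph{harmonic} if $\int(e_v-e_u)\dd\mu\gs0$ for every $v\in W^{1,2}_{X,\loc}(\Omega,Y)$ that agrees with $u$ outside a compact set. If $X$ is an orthonormal frame of a Riemannian metric and $Y$ is $CAT(0)$, then $E$ is, up to normalization, the energy of \cite{KS93}. If $Y$ is a Riemannian manifold, it is the energy of Jost and Xu \cite{JX98}, who solved the Dirichlet problem for maps into convex balls.

For singular targets, Gui, Jost and Li-Jost \cite{GJL22} proved that harmonic maps from sub-Riemannian manifolds into locally compact $CAT(0)$ spaces are H\"older continuous. The only Lipschitz result known to us is the following.

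\begin{theorem}[Assimos--Gui--Jost \cite{AGJ24}]\label{thm-AGJ}
Harmonic maps from a domain of a Heisenberg group into a $CAT(0)$ space are locally Lipschitz continuous.
\end{theorem}

It is presented in \cite{AGJ24} as a first step toward the general sub-Riemannian case. Two obstacles arise there. First, a general H\"ormander system has no symmetries. Even on a Carnot group, the symmetries are the left translations, whereas the Lipschitz constant is measured by right translations. Second, the Bochner formula for $e_u$ contains derivatives of $u$ along brackets, and these are not controlled by the energy. Already for smooth targets, the gradient estimates in \cite{CDRZ20,Dong21} require step two or a special foliation.

\subsection{Main results on the Lipschitz regularity}
Our main result settles the problem for all H\"ormander systems. Throughout, $CAT(0)$ spaces are complete, and they need not be locally compact.

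\begin{theorem}\label{main-thm}
Let $X$ satisfy H\"ormander's condition on $\Omega$, let $Y$ be a $CAT(0)$ space, and let $u:\Omega\to Y$ be harmonic. Then $u$ has a locally Lipschitz representative. Moreover, if $U\Subset\Omega$ is open and $K\subset U$ is compact, then
\begin{equation}\label{equ-1.2}
\Lip(u|_K)\ls C\inf_{P\in Y}\|d_Y(u,P)\|_{L^2(U)},
\end{equation}
where $C$ depends only on $X,\mu,K$ and $U$.
\end{theorem}

The parabolic counterpart also holds. Weak solutions are understood as gradient flows of $E/2$, in the sense of Mayer \cite{May98} and Jost \cite{Jost98}; see Definition \ref{def-7.1}.

\begin{theorem}\label{thm-flow}
Let $X$ and $Y$ be as in Theorem \ref{main-thm}, and let $\mu(\Omega)<\infty$. Then every weak solution of the harmonic map heat flow is locally Lipschitz on $\Omega\times(0,\infty)$ for the distance $d_X(x,y)+|t-t'|$.
\end{theorem}

Both theorems are deduced from a statement about a differential inequality.

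\begin{theorem}\label{thm-general}
Let $X$ and $Y$ be as in Theorem \ref{main-thm}, let $\Lambda\gs0$, and let $u\in W^{1,2}_{X,\loc}(\Omega,Y)$. Suppose that for every $P\in u(\Omega)$,
\begin{equation}\label{equ-1.3}
\Delta_Xd_Y^2(u,P)\gs2e_u-\Lambda\,(1+e_u^{\,p})\,d_Y(u,P)
\end{equation}
in the sense of distributions, where either $p=\frac12$, or $p=1$ and $u$ is continuous. Then $u$ has a locally Lipschitz representative. If $p=\frac12$, then for $K\subset U\Subset\Omega$ as above,
\begin{equation}\label{equ-1.4}
\Lip(u|_K)\ls C(X,\mu,\Lambda,K,U)\Big(1+\inf_{P\in Y}\|d_Y(u,P)\|_{L^2(U)}\Big).
\end{equation}
\end{theorem}

We record two further consequences.

\begin{corollary}\label{coro-kappa}
Let $X$ satisfy H\"ormander's condition, and let $Y$ be a complete, locally $CAT(\kappa)$ space, $\kappa\in\mathbb R$. Then every continuous harmonic map $u:\Omega\to Y$ is locally Lipschitz.
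\end{corollary}

\begin{corollary}\label{coro-Liouville}
Let $u$ be a harmonic map from a Carnot group $G$, with its Haar measure, into a $CAT(0)$ space. If $u$ has sublinear growth, then it is constant. If $u$ has at most linear growth, then it is globally Lipschitz and factors through $G/[G,G]$.
\end{corollary}

\subsection{Outline of the proof and organization of the paper}
Our starting point is an idea of Zhang and Zhu \cite[Theorem 3.4]{ZZ26}: the squared distance between two solutions is a subsolution, \emph{with a nonnegative remainder} that compares their derivatives. They apply it to a solution and its translate in time. Translates in space appear already in \cite{KS93}. As in \cite{ZZ18} and \cite[Sect.~7]{ZZ26}, we study the two-point function
$$F(x,y):=d_Y\big(u(x),u(y)\big).$$
The Hamilton--Jacobi argument of those papers needs a lower Ricci bound. We replace it by an argument that extracts information from the remainder.

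In Sect.~2, we collect the preliminaries. They include the theorem of Rothschild and Stein, by which $X$ can be lifted to a system that is close, at small scales, to the generators $Z_i$ of a Carnot group $G$.

The first step, in Sect.~3, is the subsolution property. Up to lower order terms,
\begin{equation}\label{equ-1.5}
\sum_i(X_i^x+X_i^y)^2F^2\gs2\sum_iD_i,\qquad D_i:=|X_iu|^2(x)+|X_iu|^2(y)+X^x_iX^y_iF^2\gs0.
\end{equation}
This is a linear inequality for a scalar function, in the spirit of Kruzhkov's doubling of variables \cite{Kru70}. We can therefore replace $X_i$ by $Z_i$ on the test function, at a small cost. It follows that $x\mapsto F^2(x,gx)$ is almost subharmonic, although $x\mapsto u(gx)$ need not even have finite energy. A scale-invariant H\"older estimate is derived from this in Sect.~4.

The second step, in Sect.~5, uses the remainder. The function $D_i$ dominates the remainder $(|X_iu|(x)-|X_iu|(y))^2$ of \cite{ZZ26}, and it has an additional property: its integral over a pair of integral curves of $X_i$ controls how far their images are from geodesics. Hence $u$ is nearly straight along these curves, on average and with a power rate. Convexity of $d_Y$ then forces
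\begin{equation}\label{equ-1.6}
F(x,xh)\lesssim|h|^{1+\gamma}\qquad\text{for }h\in[G,G],
\end{equation}
on average in $x$ and in a suitable range of scales. That straightness along horizontal lines makes the commutators collapse is the principle behind the nonembedding theorems of Pauls \cite{Pau01} and Li \cite{Li14}. What we gain from the equation is the power $\gamma$.

The third step, in Sect.~6, makes \eqref{equ-1.6} pointwise, one layer of $G$ at a time. Left and right translations differ by commutators, so they become interchangeable. As a result, the difference quotients at scale $t$ exceed those at scale $2t$ by a factor of at most $1+Ct^{\gamma'}$, for some $\gamma'>0$. The product of these factors over dyadic scales converges, and Theorem \ref{thm-general} follows.

Heat flows and $CAT(\kappa)$ targets are treated in Sect.~7. The Lipschitz estimate in time there follows \cite{ZZ26}.

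\section{Preliminaries and notations}

\subsection{Sobolev spaces of maps}
Let $(Y,d_Y)$ be a complete metric space. All maps are Borel and have separable range. We write $u\in L^2(\Omega,Y)$ if $d_Y(u,P)\in L^2(\Omega)$ for $P\in Y$. We write $u\in W^{1,2}_X(\Omega,Y)$ if, in addition, for each $i$ there is $a_i\in L^2(\Omega)$ such that the distributional derivatives satisfy
$$|X_id_Y(u,P)|\ls a_i\quad\text{a.e.,\quad for every }P\in Y.$$
The least such $a_i$ is denoted by $|X_iu|$. The local spaces are defined in the usual way. The next lemma shows that this agrees with \eqref{equ-1.1}; compare \cite{KS93,GT21}. We omit the index $i$.

\begin{lemma}\label{lem-2.1}
{\rm(1)} If $u\in W^{1,2}_{X,\loc}(\Omega,Y)$, then for each $t>0$ and a.e.\ $x$ for which $\Phi_tx$ is defined,
\begin{equation}\label{equ-2.1}
d_Y\big(u(\Phi_tx),u(x)\big)\ls\int_0^t|Xu|(\Phi_\tau x)\dd\tau .
\end{equation}
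Moreover, $t^{-1}d_Y(u\circ\Phi_t,u)\to|Xu|$ in $L^2_\loc$ as $t\to0^+$.

{\rm(2)} Let $u\in L^2_\loc(\Omega,Y)$ and $t^{-2}d_Y^2(u\circ\Phi_t,u)\ls g_t$, where $g_t\to g$ in $L^1_\loc$ as $t\to0^+$. Then $|Xu|$ exists and $|Xu|^2\ls g$.
\end{lemma}

\begin{proof}
Every distribution $f$ satisfies $f\circ\Phi_t-f=\int_0^t(Xf)\circ\Phi_\tau\dd\tau$. In the situation of (2), the difference quotients of $f=d_Y(u,P)$ are bounded by $\sqrt{g_t}$ and converge to $Xf$ as distributions. This proves (2).

For (1), let $\{P_j\}$ be dense in the range of $u$, and put $f_j=d_Y(u,P_j)$ and $a=\sup_j|Xf_j|\ls|Xu|$. Since $d_Y(u(x),u(y))=\sup_j|f_j(x)-f_j(y)|$, we have for every $l$
$$\max_{j\ls l}\frac{|f_j\circ\Phi_t-f_j|}t\ls\frac{d_Y(u\circ\Phi_t,u)}t\ls\frac1t\int_0^ta\circ\Phi_\tau\dd\tau .$$
The outer terms converge in $L^2_\loc$ to $\max_{j\ls l}|Xf_j|$ and to $a$. Hence the middle term converges to $a$, and (2) gives $|Xu|=a$.
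\end{proof}

\subsection{$CAT(0)$ spaces}
We abbreviate $d_Y(P,Q)$ by $d_{PQ}$. A complete geodesic space is $CAT(0)$ if, whenever $P_\lambda$ is the point of a geodesic $PS$ with $d_{PP_\lambda}=\lambda d_{PS}$,
\begin{equation}\label{equ-2.2}
d^2_{QP_\lambda}\ls(1-\lambda)d^2_{QP}+\lambda d^2_{QS}-\lambda(1-\lambda)d^2_{PS}\qquad\text{for all }Q.
\end{equation}
Geodesics are then unique. We denote by ${\rm mid}(P,S)$ the midpoint of $PS$. We use the convexity of the distance,
\begin{equation}\label{equ-2.3}
d_Y\big({\rm mid}(P,S),{\rm mid}(Q,R)\big)\ls\tfrac12d_{PQ}+\tfrac12d_{SR},
\end{equation}
and Reshetnyak's quadrilateral inequality
\begin{equation}\label{equ-2.4}
\big|d^2_{PR}+d^2_{QS}-d^2_{PS}-d^2_{QR}\big|\ls2\,d_{PQ}\,d_{RS};
\end{equation}
see \cite[Corollary 2.1.3]{KS93}. Berg and Nikolaev \cite{BN08} interpret \eqref{equ-2.4} as a Cauchy--Schwarz inequality, and this is how it enters below.

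\subsection{Carnot groups and the lifting theorem}
Let $G$ be a Carnot group of step $s$, with Lie algebra $V_1\oplus\dots\oplus V_s$, identity $e$, dilations $\delta_R$ and homogeneous dimension $Q=\sum j\dim V_j$. Let $Z_1,\dots,Z_m$ be a basis of $V_1$, viewed as left-invariant vector fields. The flow of $Z_i$ is $x\mapsto xe^{tZ_i}$, and $\Delta_G:=\sum Z_i^2$.

We use exponential coordinates. The Euclidean norm $\|\cdot\|$, the $C^2$ norms and the measure ${\rm d}x$ refer to them; this measure is invariant under left and right translations. We write $d_G(x,y)=|x^{-1}y|$ for the Carnot--Carath\'eodory distance, and $B_R=\{|x|<R\}$. Thus $|x^{-1}|=|x|$, $|xy|\ls|x|+|y|$, and $|x|$ is comparable to $\sum_j\|x_j\|^{1/j}$, where $x_j\in V_j$ are the components of $x$. On bounded sets,
\begin{equation}\label{equ-2.5}
C^{-1}\|x-y\|\ls d_G(x,y)\ls C\|x-y\|^{1/s}.
\end{equation}
The normal subgroups $G_j:=\exp(V_j\oplus\dots\oplus V_s)$ satisfy $[G,G_j]\subset G_{j+1}$, $G_2=[G,G]$ and $G_{s+1}=\{e\}$. We need two more standard facts \cite{Fol75,BLU07}.
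\begin{itemize}
\item Every $b\in G$ is a product of at most $C$ elements of the form $e^{tZ_i}$ with $|t|\ls C|b|$.
\item If $Q\gs3$, then $-\Delta_G$ has a fundamental solution $\Gamma$ with pole at $e$ which is smooth and positive on $G\setminus\{e\}$ and homogeneous of degree $2-Q$.
\end{itemize}

Now let $X$ be a H\"ormander system. Adding zero vector fields changes neither $d_X$, nor $\Delta_X$, nor $e_u$. So we may assume $m\gs3$, and then the group below has $Q\gs3$.

\begin{proposition}\label{prop-2.2}
Each $x_0\in\Omega$ has arbitrarily small neighborhoods $U_0\Subset\Omega$ with the following property. There are a bounded open set $M=U_0\times V\subset\mathbb R^n\times\mathbb R^{n'}$ containing $\xi_0=(x_0,0)$, a H\"ormander system
$$\tilde X_i=X_i+\sum_{j=1}^{n'}a_{ij}(x,z)\,\partial_{z_j}\qquad\text{on }M,$$
a Carnot group $G$ with generators $Z_1,\dots,Z_m$, and constants $A\gs1$, $R_0\in(0,1)$, such that the following holds. Let $d$ and $\cB(\xi,R)$ be the distance and the balls of $\tilde X$, and put $M_R=\cB(\xi_0,R)$. Then $M_{10AR_0}\Subset M$, and for $\xi\in M_{R_0}$ there are charts $\Psi_\xi:B_{8R_0}\to M$ with $\Psi_\xi(e)=\xi$. For $R\ls R_0$, put
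$$\Psi_{\xi,R}:=\Psi_\xi\circ\delta_R,\qquad X_i^{\xi,R}:=R\,\Psi_{\xi,R}^*\tilde X_i .$$
\begin{enumerate}
\item $\|X_i^{\xi,R}-Z_i\|_{C^2(B_8)}\ls AR$.
\item The Jacobian of $\Psi_\xi$ lies between $1/A$ and $A$, and $\cB(\xi,\rho/A)\subset\Psi_\xi(B_\rho)\subset\cB(\xi,A\rho)$ for $\rho\ls8R_0$.
\item For $x,y\in B_8$,
$$d(\Psi_{\xi,R}x,\Psi_{\xi,R}y)\ls AR\min\big\{\|x-y\|^{1/s},\ d_G(x,y)+R^{1/s}\big\}.$$
\item Any $\xi,\zeta\in M_{R_0}$ can be joined by at most $A$ arcs of integral curves of the fields $\pm\tilde X_i$, each of duration at most $A\,d(\xi,\zeta)$.
\item If $u\in W^{1,2}_{\tilde X}(M,Y)$, then for all $\xi,\zeta\in M_{R_0}$ outside a null set,
$$d_Y\big(u(\xi),u(\zeta)\big)\ls A\,d(\xi,\zeta)\big(\mathcal M\sqrt{e_u}(\xi)+\mathcal M\sqrt{e_u}(\zeta)\big),$$
where $\mathcal M$ is the centered maximal operator over balls of radius at most $A\,d(\xi,\zeta)$.
\end{enumerate}
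\end{proposition}

\begin{proof}
The lifting and the charts are those of Rothschild and Stein \cite[Theorems 4 and 5]{RS76}. They prove that $\Psi_\xi$ depends smoothly on $\xi$ and that $\Psi_\xi^*\tilde X_i-Z_i$ has local degree $\ls0$. This means that its $V_j$-component vanishes at $e$ to weighted order at least $j$. After dilation, $X_i^{\xi,R}-Z_i=O(R)$ with all derivatives on bounded sets, which gives (1). Assertions (2) and (4) are the ball-box theorem of Nagel, Stein and Wainger \cite{NSW85}; see also \cite{Mor00} for the form (4).

For (3), note that for small $R$ the brackets of the $X_i^{\xi,R}$ of length at most $s$ span, uniformly on bounded sets. Hence the velocity of the segment from $x$ to $y$ is a combination of them with coefficients $O(\|x-y\|)$. Along the image of this segment in $M$, a bracket of the $\tilde X_i$ of length $j$ has a coefficient of size at most $(CR\|x-y\|^{1/s})^j$. The first bound follows from the equivalence of distances in \cite{NSW85}. For the second bound, start at $x$ and follow the fields $X_i^{\xi,R}$ with the controls of a $d_G$-geodesic from $x$ to $y$. By Gronwall's inequality, the endpoint $y'$ satisfies $\|y'-y\|\ls CR$. Now apply the first bound to $y'$ and $y$, on a larger ball.

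For real functions, (5) follows from Jerison's Poincar\'e inequality \cite{Jer86}; see \cite[Theorem 3.2 and Sect.~11]{HK00}. For maps, apply it to the functions $f_j$ in the proof of Lemma \ref{lem-2.1}.
\end{proof}

By (2), small balls $\cB(\xi,\rho)$ have volume comparable to $\rho^Q$.

\section{The subsolution property of the two-point function}

From now on, $Y$ is a $CAT(0)$ space unless stated otherwise. The main result of this section is Theorem \ref{thm-3.5}.

\subsection{Variations in the target}
The first lemma is a directional version of \cite[Lemma 3.2]{ZZ26}.

\begin{lemma}\label{lem-3.1}
Let $u,v\in W^{1,2}_{X,\loc}(\Omega,Y)$, $w=d_Y^2(u,v)$, and $\lambda\in C_c^\infty(\Omega)$ with $0\ls\lambda\ls1$. Let $u_\lambda(x)$ and $v_\lambda(x)$ be the points of the geodesic $u(x)v(x)$ at distance $\lambda(x)\sqrt{w(x)}$ from $u(x)$ and from $v(x)$, respectively. Then $u_\lambda,v_\lambda\in W^{1,2}_{X,\loc}(\Omega,Y)$ and
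\begin{equation}\label{equ-3.1}
e_{u_\lambda}+e_{v_\lambda}-e_u-e_v\ls-\sum_iX_i\lambda\,X_i\big((1-2\lambda)w\big)-2\lambda(1-\lambda)\sum_i\big(|X_iu|-|X_iv|\big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_\lambda$ and $Q_\nu$ divide the geodesics $PS$ and $QR$ in the ratios $\lambda$ and $\nu$, and put $\theta=\lambda+\nu-2\lambda\nu$. Applying \eqref{equ-2.2} along both geodesics gives
\begin{align*}
d^2_{P_\lambda Q_\nu}+d^2_{P_{1-\lambda}Q_{1-\nu}}\ls{}&\theta(d^2_{PR}+d^2_{QS})+(1-\theta)(d^2_{PQ}+d^2_{RS})\\
&-2\lambda(1-\lambda)d^2_{PS}-2\nu(1-\nu)d^2_{QR}.
\end{align*}
By \eqref{equ-2.4}, the right-hand side is at most
$$d^2_{PQ}+d^2_{RS}-(\lambda-\nu)\big[(1-2\lambda)d^2_{PS}-(1-2\nu)d^2_{QR}\big]-\theta(d_{PQ}-d_{RS})^2 .$$
Take for $(P,S,\lambda)$ and $(Q,R,\nu)$ the values of $(u,v,\lambda)$ at $x$ and at $\Phi_t^ix$, and divide by $t^2$. By Lemma \ref{lem-2.1}, we have $X_i\sqrt w\in L^2_\loc$, and the last expression divided by $t^2$ converges in $L^1_\loc$. We conclude by Lemma \ref{lem-2.1}(2) and by summing over $i$.
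\end{proof}

\begin{corollary}\label{coro-3.2}
If $u$ is harmonic, then $\Delta_Xd_Y^2(u,P)\gs2e_u$ for every $P\in Y$.
\end{corollary}

\begin{proof}
Take $v\equiv P$ and $\lambda=\tau\varphi$ with $0\ls\varphi\in C_c^\infty(\Omega)$. The integral of the left-hand side of \eqref{equ-3.1} is nonnegative. Divide by $\tau$ and let $\tau\to0^+$.
\end{proof}

\subsection{Approximate solutions on a Carnot group}
Fix a Carnot group $G$ with $Q\gs3$. In this subsection, the constants depend only on $G$ and its generators.

\begin{defn}\label{def-3.3}
Let $0<\epsilon\ls1$. An \emph{$\epsilon$-solution} consists of smooth vector fields $X_1,\dots,X_m$ on $B_8\subset G$ with $\|X_i-Z_i\|_{C^2(B_8)}\ls\epsilon$, and of a map $v\in W^{1,2}_X(B_8,Y)$ such that, for every $P\in v(B_8)$,
\begin{equation}\label{equ-3.2}
\sum_iX_i^2\,d_Y^2(v,P)\gs2e_v-\epsilon\big(1+e_v+d_Y^2(v,P)\big)
\end{equation}
in the sense of distributions. We then write
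$$F(x,y):=d_Y\big(v(x),v(y)\big),\qquad\cH:=1+\iint_{B_8\times B_8}F^2\dd x\dd y .$$
\end{defn}

Test \eqref{equ-3.2} with a fixed cut-off function, put $P=v(y)$, and integrate in $y$. This gives the Caccioppoli inequality
\begin{equation}\label{equ-3.3}
\int_{B_7}e_v\dd x\ls C\cH .
\end{equation}
Fix $t_*\in(0,\frac12)$, depending only on $G$, such that for $x\in B_7$ and $|t|\ls t_*$ we have $d_G(x,\Phi^i_tx)\ls\frac12$ and the Jacobian of $\Phi_t^i$ lies in $[\frac12,2]$. We write $X_i^x$ and $X_i^y$ for $X_i$ acting on the first and on the second variable.

\begin{lemma}\label{lem-3.4}
The distribution
$$D_i(x,y):=|X_iv|^2(x)+|X_iv|^2(y)+X_i^xX_i^yF^2(x,y)$$
is a nonnegative locally integrable function on $B_8\times B_8$. For $0<t\ls t_*$, put
$$S_{i,t}(x):=t\int_0^t|X_iv|^2(\Phi^i_\tau x)\dd\tau-F^2(x,\Phi^i_tx).$$
Then $S_{i,t}\gs0$ a.e., and for a.e.\ $(x,y)\in B_7\times B_7$,
\begin{equation}\label{equ-3.4}
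S_{i,t}(x)+S_{i,t}(y)\ls\int_0^t\!\!\int_0^tD_i(\Phi^i_\tau x,\Phi^i_{\tau'}y)\dd\tau\dd\tau'.
\end{equation}
\end{lemma}

\begin{proof}
We omit $i$. In the sense of distributions,
\begin{equation}\label{equ-3.5}
\begin{split}
&\int_0^t\!\!\int_0^t(X^xX^yF^2)(\Phi_\tau x,\Phi_{\tau'}y)\dd\tau\dd\tau'\\
&\qquad=F^2(\Phi_tx,\Phi_ty)-F^2(\Phi_tx,y)-F^2(x,\Phi_ty)+F^2(x,y).
\end{split}
\end{equation}
By \eqref{equ-2.4}, the right-hand side is at most $2F(x,\Phi_tx)F(y,\Phi_ty)$ in absolute value. Divide by $t^2$ and let $t\to0^+$. By Lemma \ref{lem-2.1}(1), $X^xX^yF^2$ is a function, and its absolute value is at most $2|Xv|(x)|Xv|(y)$. Hence
$$D(x,y)\gs\big(|Xv|(x)-|Xv|(y)\big)^2\gs0,$$
and \eqref{equ-3.5} holds almost everywhere. Its right-hand side is at least $-F^2(x,\Phi_tx)-F^2(y,\Phi_ty)$, which gives \eqref{equ-3.4}. Finally, $S_t\gs0$ by \eqref{equ-2.1} and the Cauchy--Schwarz inequality.
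\end{proof}

\begin{theorem}\label{thm-3.5}
Let $(X,v)$ be an $\epsilon$-solution. For all nonnegative $\varphi\in C_c^\infty(B_5)$ and $\eta\in C_c^\infty(B_2)$,
\begin{equation}\label{equ-3.6}
\begin{split}
2\sum_i\iint\varphi(x)\eta(g)D_i(x,gx)\dd x\dd g\ls{}&\iint\Delta_G\varphi(x)\,\eta(g)F^2(x,gx)\dd x\dd g\\
&+C\epsilon\cH\|\varphi\|_{C^2}\|\eta\|_{C^2}.
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
Use \eqref{equ-3.2} in the variable $x$ with $P=v(y)$, and in the variable $y$ with $P=v(x)$. Adding $2\sum X_i^xX_i^yF^2$, we get
$$\sum_i(X_i^x+X_i^y)^2F^2\gs2\sum_iD_i-\epsilon\big(2+e_v(x)+e_v(y)+2F^2\big)$$
as distributions on $B_8\times B_8$. We test this with $\phi(x,y)=\varphi(x)\eta(yx^{-1})$, which is supported in $B_7\times B_7$. By \eqref{equ-3.3}, the last term contributes at most $C\epsilon\cH\|\phi\|_{C^0}$.

The fields $Z_i$ are divergence free and $\|X_i-Z_i\|_{C^2}\ls\epsilon$. Hence the formal adjoint of $\sum(X^x_i+X^y_i)^2$, applied to $\phi$, differs from $\sum(Z_i^x+Z_i^y)^2\phi$ by at most $C\epsilon\|\phi\|_{C^2}$. Since $(ye^{tZ_i})(xe^{tZ_i})^{-1}=yx^{-1}$, we have
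$$\sum_i(Z_i^x+Z_i^y)^2\phi=\Delta_G\varphi(x)\,\eta(yx^{-1}).$$
The substitution $y=gx$ now gives \eqref{equ-3.6}.
\end{proof}

\begin{corollary}\label{coro-3.6}
There is a probability density $k\in C_c^\infty(B_1)$, depending only on $G$, with the following property. Put $k_\sigma=\sigma^{-Q}k\circ\delta_{1/\sigma}$. For every $\epsilon$-solution, every $\sigma\in(0,1]$ and every nonnegative $\eta\in C^\infty_c(B_2)$,
\begin{equation}\label{equ-3.7}
\iint\big(k_\sigma(x)-k(x)\big)\eta(g)F^2(x,gx)\dd x\dd g\ls C\epsilon\cH\sigma^{-Q-2s}\|\eta\|_{C^2}.
\end{equation}
\end{corollary}

\begin{proof}
Choose $a>\max_{|x|=1}\Gamma(x)$, and a smooth concave function $\chi$ with $\chi(t)=t$ for $t\ls a$ and $\chi$ constant for $t\gs2a$. The functions
$$\Gamma_\sigma:=\sigma^{2-Q}\chi(\sigma^{Q-2}\Gamma)=\sigma^{2-Q}\,\Gamma_1\circ\delta_{1/\sigma}$$
are smooth on $G$. Put $k=-\Delta_G\Gamma_1=-\chi''(\Gamma)\sum(Z_i\Gamma)^2\gs0$. Since $\Gamma-\Gamma_1$ has compact support in $B_1$, so does $k$, and $\int k=1$.

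Because $\chi(t)/t$ is nonincreasing, $\varphi=\Gamma_\sigma-\Gamma_1$ is nonnegative. It has compact support in $B_1$, and it satisfies $\Delta_G\varphi=k-k_\sigma$ and $\|\varphi\|_{C^2}\ls C\sigma^{-Q-2s}$. Insert it in \eqref{equ-3.6} and use $D_i\gs0$.
\end{proof}

\section{Local H\"older continuity}

Let $u$ be as in Theorem \ref{thm-general}, and fix $x_0\in\Omega$. Since $|X_id_Y^2(u,P)|\ls2d_Y(u,P)\sqrt{e_u}$, we may replace $\Delta_X$ by $\sum X_i^2$ in \eqref{equ-1.3}, after increasing $\Lambda$ on a neighborhood of $x_0$.

We use the lifting of Proposition \ref{prop-2.2}, and regard $u$ as a map on $M$ that does not depend on $z$. On distributions independent of $z$, the field $\tilde X_i$ acts as $X_i$. Hence the energy density is unchanged, and
\begin{equation}\label{equ-4.1}
\sum_i\tilde X_i^2\,d_Y^2(u,P)\gs2e_u-\Lambda(1+e_u^{\,p})\,d_Y(u,P)\qquad\text{on }M.
\end{equation}
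By continuity in $P$, this holds for all $P$ in the closure of the range of $u$. Here and in Sect.~6.2, the constants $C$ depend only on the lifting and on $\Lambda$.

\begin{lemma}\label{lem-4.1}
Let $\xi\in M_{R_0}$, $R\ls R_0$ and $\lambda\gs R$. Put $\varpi=0$ if $p=\frac12$, and $\varpi={\rm diam}\,u(\Psi_{\xi,R}(B_8))$ if $p=1$. Then the fields $X^{\xi,R}$ and the map
$$v:=u\circ\Psi_{\xi,R}:B_8\to(Y,d_Y/\lambda)$$
form an $\epsilon$-solution whenever $C_0(R+\varpi)\ls\epsilon\ls1$, for a suitable constant $C_0$.
\end{lemma}

\begin{proof}
The condition on the fields is Proposition \ref{prop-2.2}(1). We have $e_v=(R/\lambda)^2e_u\circ\Psi_{\xi,R}$. Let $P\in v(B_8)$ and $f=d_Y(v,P)/\lambda$. Multiplying \eqref{equ-4.1} by $(R/\lambda)^2$, we find that $\sum(X_i^{\xi,R})^2f^2-2e_v$ is bounded below by
$$-\Lambda R(1+\sqrt{e_v})f\quad\text{if }p=\tfrac12,\qquad\quad-\Lambda Rf-\Lambda\varpi e_v\quad\text{if }p=1.$$
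In both cases \eqref{equ-3.2} follows.
\end{proof}

For the rest of the paper, we put $\alpha:=\frac1{2s}$. Let
$$\omega(\xi,R):=R+\inf_{P\in Y}\Big(\fint_{\cB(\xi,R)}d_Y^2(u,P)\Big)^{1/2}.$$

\begin{theorem}\label{thm-4.2}
The map $u$ has a continuous representative on $M_{R_0/2}$. There is $R_1>0$ such that, for $\xi,\zeta\in M_{R_0/2}$ and $4d(\xi,\zeta)\ls R\ls R_1$,
\begin{equation}\label{equ-4.2}
d_Y\big(u(\xi),u(\zeta)\big)\ls C\Big(\frac{d(\xi,\zeta)}R\Big)^\alpha\omega(\xi,R).
\end{equation}
If $p=\frac12$, then $R_1$ does not depend on $u$ or $Y$.
\end{theorem}

\begin{proof}
Let $\xi\in M_{R_0/2}$ and let $R$ be small. Take $v$ as in Lemma \ref{lem-4.1}, with $\lambda=\omega(\xi,8AR)$ and $\epsilon=C_0(R+\varpi)$. Then $\cH\ls C$ by Proposition \ref{prop-2.2}(2), and $\epsilon\to0$ as $R\to0$, uniformly in $\xi$.

Fix a nonnegative $\eta_0\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. For small $\sigma$, we use \eqref{equ-3.7} with $\eta=\sigma^{-Q}\eta_0\circ\delta_{1/\sigma}$, for which $\|\eta\|_{C^2}\ls C\sigma^{-Q-2s}$. If $x,y\in B_\sigma$, then $\eta(yx^{-1})=\sigma^{-Q}$. Hence
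\begin{equation}\label{equ-4.3}
\iint k_\sigma(x)\eta(g)F^2(x,gx)\dd x\dd g\gs\frac1{C\lambda^2}\inf_{P\in Y}\fint_{\cB(\xi,\sigma R/A)}d^2_Y(u,P).
\end{equation}

If $x\in B_1$ and $g\in B_{3\sigma}$, then $\|gx-x\|\ls C\sigma$. By Proposition \ref{prop-2.2}(3), the images of $x$ and $gx$ under $\Psi_{\xi,R}$ are at distance at most $CR\sigma^{1/s}$. Since the fields $X_i^{\xi,R}$ are bounded, the balls of radius $ACR\sigma^{1/s}$ around these images lie in $\Psi_{\xi,R}(B_3)$ when $\sigma$ is small. Therefore Proposition \ref{prop-2.2}(5), the $L^2$ maximal theorem and \eqref{equ-3.3} give
\begin{equation}\label{equ-4.4}
\iint k(x)\eta(g)F^2(x,gx)\dd x\dd g\ls C\sigma^{2/s}\int_{B_3}e_v\dd x\ls C\sigma^{2/s}.
\end{equation}
Combining \eqref{equ-3.7}, \eqref{equ-4.3} and \eqref{equ-4.4}, we obtain
$$\omega(\xi,\sigma R/A)\ls C\big(\sigma^{1/s}+\epsilon^{1/2}\sigma^{-Q-2s}\big)\,\omega(\xi,8AR).$$
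Put $\vartheta=\sigma/(8A^2)$. Choosing first $\sigma$ and then $R_1$ small, we get $\omega(\xi,\vartheta R)\ls\vartheta^\alpha\omega(\xi,R)$ for all $R\ls R_1$. By iteration,
\begin{equation}\label{equ-4.5}
\omega(\xi,\rho)\ls C(\rho/R)^\alpha\,\omega(\xi,R)\qquad\text{for }0<\rho\ls R\ls R_1 .
\end{equation}

We finish with Campanato's argument. Choose $P(\xi,\rho)\in Y$ whose root mean square distance from $u$ on $\cB(\xi,\rho)$ is at most $\omega(\xi,\rho)$. For two nested balls of comparable radii, the chosen points are at distance at most $C$ times the sum of the two values of $\omega$. By \eqref{equ-4.5}, $P(\xi,\rho)$ converges as $\rho\to0$ to a point $\bar u(\xi)$, and $d_Y(\bar u(\xi),P(\xi,\rho))\ls C\omega(\xi,\rho)$. At Lebesgue points, $\bar u=u$. For $\rho=d(\xi,\zeta)$, compare the balls $\cB(\zeta,\rho)\subset\cB(\xi,2\rho)$. This gives $d_Y(\bar u(\xi),\bar u(\zeta))\ls C\omega(\xi,2\rho)$, and \eqref{equ-4.2} follows from \eqref{equ-4.5}.
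\end{proof}

\section{Collapse in the commutator directions}

In this section and in Sect.~6.1, we work on a Carnot group $G$ with $Q\gs3$. All constants and exponents depend only on $G$ and its generators.

For $0<r\ls1$, we say that an $\epsilon$-solution is \emph{Lipschitz down to scale $r$} if
\begin{equation}\label{equ-5.1}
F(x,y)\ls d_G(x,y)+r^{1-\alpha}d_G(x,y)^\alpha+\epsilon\qquad\text{for all }x,y\in B_8 .
\end{equation}
\emph{Throughout this section, $(X,v)$ is an $\epsilon$-solution that is Lipschitz down to scale $1$.} In particular, $F$ and $\cH$ are bounded by a constant. Put $\gamma_0:=\alpha/s\ls\frac12$. By \eqref{equ-2.5},
\begin{equation}\label{equ-5.2}
F(x,y)\ls C\|x-y\|^{\gamma_0}+\epsilon .
\end{equation}
Gronwall's inequality gives $\|\Phi^i_tx-xe^{tZ_i}\|\ls C\epsilon$, and hence
\begin{equation}\label{equ-5.3}
F(\Phi_t^ix,xe^{tZ_i})\ls C\epsilon^{\gamma_0}\qquad\text{for }x\in B_7,\ |t|\ls t_* .
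\end{equation}
The $L^2$ norms below are taken in the variable $x$.

\begin{lemma}\label{lem-5.1}
There is $\kappa_0>0$ such that, for all $h\in G$ with $|h|\ls1$,
\begin{gather}
\|F(x,xh)\|_{L^2(B_3)}\ls C\big(|h|+\epsilon^{\gamma_0}\big),\label{equ-5.4}\\
F(e,h)\ls\Big(\int k(x)F^2(x,hx)\dd x\Big)^{1/2}+C\epsilon^{\kappa_0}.\label{equ-5.5}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{equ-2.1}, \eqref{equ-3.3} and \eqref{equ-5.3}, we have $\|F(x,xe^{tZ_i})\|_{L^2(B_4)}\ls C(|t|+\epsilon^{\gamma_0})$ for $|t|\ls t_*$. If $|h|$ is small, write $h$ as a product of boundedly many such exponentials with $|t|\ls C|h|$. Then \eqref{equ-5.4} follows from the triangle inequality and the right invariance of the measure. If $|h|$ is not small, it follows from the boundedness of $F$.

Next, use \eqref{equ-3.7} with $\eta(g)=k_\sigma(h^{-1}g)$. For $g$ in the support of $\eta$ and $x\in B_1$, we have $\|gx-hx\|\ls C\sigma$. If $x\in B_\sigma$, we also have $\|x\|+\|gx-h\|\ls C\sigma$. So \eqref{equ-5.2} gives
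$$F^2(e,h)\ls\int k(x)F^2(x,hx)\dd x+C\sigma^{\gamma_0}+C\epsilon\sigma^{-2Q-4s}.$$
Taking $\sigma=\epsilon^{1/(2Q+4s+1)}$ proves \eqref{equ-5.5}.
\end{proof}

We now use the remainder in \eqref{equ-3.6}. The function
$$\beta_{i,t}(x):=d_Y\Big(v(xe^{tZ_i}),\ {\rm mid}\big(v(x),v(xe^{2tZ_i})\big)\Big)$$
measures how far $v$ is from mapping a horizontal segment to a geodesic.

\begin{lemma}\label{lem-5.2}
There is $N_0$ such that, if $0<t\ls1$ and $\epsilon\ls t^{N_0}$, then
$$\|\beta_{i,t}\|_{L^2(B_3)}\ls Ct^{1+\gamma_0}.$$
\end{lemma}

\begin{proof}
Since $\beta_{i,t}$ is bounded, we may assume that $t$ is small. Put $T=2t$, $\ell=\dim G$ and $N_0=\max\{\ell+3,2/\gamma_0\}$. We omit the index of $\Phi$.

Integrate \eqref{equ-3.4}, with $T$ in place of $t$, over the set $\{x\in B_3,\ \|y-x\|<T\}$. On the right-hand side, change variables to $x'=\Phi_\tau x$ and $y'=\Phi_{\tau'}y$. Then $x'\in B_4$ and $\|y'-x'\|\ls CT$, so that $y'=gx'$ with $\|g\|\ls C'T$. Since $D_i$ and $S_{i,T}$ are nonnegative, we obtain
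$$\int_{B_3}S_{i,T}\dd x\ls CT^2\cdot T^{-\ell}\int_{\|g\|\ls C'T}\int_{B_4}D_i(x,gx)\dd x\dd g .$$
Apply Theorem \ref{thm-3.5} with a fixed $\varphi$ equal to $1$ on $B_4$. Take $\eta$ equal to $T^{-\ell}$ on $\{\|g\|\ls C'T\}$, supported in $\{\|g\|\ls2C'T\}$, with $0\ls\eta\ls T^{-\ell}$ and $\|\eta\|_{C^2}\ls CT^{-\ell-2}$. By \eqref{equ-5.2}, $F(x,gx)\ls CT^{\gamma_0}$ on the support of $\varphi(x)\eta(g)$. Therefore
\begin{equation}\label{equ-5.6}
\int_{B_3}S_{i,T}\dd x\ls CT^2\big(T^{2\gamma_0}+\epsilon T^{-\ell-2}\big)\ls CT^{2+2\gamma_0}.
\end{equation}

On the other hand, \eqref{equ-2.2}, \eqref{equ-2.1} and the Cauchy--Schwarz inequality give, for a.e.\ $x$,
\begin{align*}
d_Y^2\Big(v(\Phi_tx),{\rm mid}\big(v(x),v(\Phi_Tx)\big)\Big)&\ls\tfrac12F^2(x,\Phi_tx)+\tfrac12F^2(\Phi_tx,\Phi_Tx)-\tfrac14F^2(x,\Phi_Tx)\\
&\ls\tfrac14S_{i,T}(x).
\end{align*}
By \eqref{equ-5.3} and \eqref{equ-2.3}, it follows that $\beta_{i,t}\ls\frac12S_{i,T}^{1/2}+C\epsilon^{\gamma_0}$. Since $\epsilon^{\gamma_0}\ls t^2$, the lemma follows from \eqref{equ-5.6}.
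\end{proof}

The main result of this section improves \eqref{equ-5.4} by a power when $h$ lies in the commutator subgroup.

\begin{theorem}\label{thm-5.3}
There are $\gamma_1\in(0,\frac12]$ and $N_1$ such that, if $h\in G_2$, $|h|\ls\rho\ls1$ and $\epsilon\ls\rho^{N_1}$, then
$$\|F(x,xh)\|_{L^2(B_1)}\ls C\rho^{1+\gamma_1}.$$
\end{theorem}

\begin{proof}
Let $\psi(x)=\min\{1,(2-|x|)^+\}$. For $|b|\ls1$, put
$$\cN(b):=\|\psi(x)F(x,xb)\|_{L^2}.$$

(i) \emph{Two inequalities for $\cN$.} We have $|\psi(xa^{-1})-\psi(x)|\ls|a|$. By right invariance and \eqref{equ-5.4}, for $|a|,|b|\ls1$,
\begin{equation}\label{equ-5.7}
\Big|\,\|\psi(x)F(xa,xab)\|_{L^2}-\cN(b)\Big|\ls C|a|\big(|b|+\epsilon^{\gamma_0}\big).
\end{equation}
Let $t$ be small and $\epsilon\ls t^{N_0}$. If $|a|,|b|\ls Ct$, the triangle inequality for the points $v(x)$, $v(xa)$, $v(xab)$ gives
\begin{equation}\label{equ-5.8}
|\cN(ab)-\cN(a)|\ls\cN(b)+Ct^2,\qquad|\cN(ab)-\cN(b)|\ls\cN(a)+Ct^2 .
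\end{equation}
Now take $a=e^{tZ_i}$. By \eqref{equ-2.3},
$$F(xa,xba)\ls\tfrac12F(x,xb)+\tfrac12F(xa^2,xba^2)+\beta_{i,t}(x)+\beta_{i,t}(xb).$$
Multiply by $\psi$ and take $L^2$ norms. By \eqref{equ-5.7} and Lemma \ref{lem-5.2},
\begin{equation}\label{equ-5.9}
\cN(a^{-1}ba)\ls\tfrac12\cN(b)+\tfrac12\cN(a^{-2}ba^2)+Ct^{1+\gamma_0}.
\end{equation}

We shall prove, by downward induction on $j=s+1,\dots,2$, that there are $\gamma\in(0,\gamma_0]$ and $N\gs N_0$ with
\begin{equation}\label{equ-5.10}
\cN(h)\ls C\rho^{1+\gamma}\qquad\text{whenever }h\in G_j,\quad|h|\ls\rho\ls1,\quad\epsilon\ls\rho^N.
\end{equation}
The case $j=2$ implies the theorem, and the case $j=s+1$ is trivial. Let $2\ls j\ls s$, and assume \eqref{equ-5.10} for $j+1$, with exponents $\gamma$ and $N$. Since $\cN$ is bounded, only small $\rho$ matter. Put $\theta=\gamma/4$, so that
\begin{equation}\label{equ-5.11}
(1-\theta)(1+\gamma)\gs1+\theta .
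\end{equation}

(ii) \emph{One bracket.} The space $V_j$ has a basis consisting of vectors $W=[W',Z_i]$ with $W'\in V_{j-1}$. Fix one of them, and put $f(\tau)=\cN(e^{\tau W})$. Let $\tau_0>0$ be a small constant. Given $0<|\tau|\ls\tau_0$ with $\epsilon\ls|\tau|^N$, define
$$\varrho=|\tau|^{1/j},\qquad t=\varrho^{1-\theta},\qquad a=e^{tZ_i},\qquad b=e^{(\tau/t)W'}.$$
Then $|b|\ls C\varrho^{1+\theta/(j-1)}$, so \eqref{equ-5.4} gives $\cN(b)\ls C\varrho^{1+\theta/s}$. The layer $V_j$ is central modulo $G_{j+1}$. Hence, for $l=1,2$,
$$a^{-l}ba^l=b\,e^{l\tau W}c_l\qquad\text{with }c_l\in G_{j+1}.$$
By the triangle inequality, $|c_l|\ls Ct$. The induction hypothesis and \eqref{equ-5.11} give $\cN(c_l)\ls Ct^{1+\gamma}\ls C\varrho^{1+\theta}$. By \eqref{equ-5.8},
$$\big|\cN(a^{-l}ba^l)-f(l\tau)\big|\ls C\varrho^{1+\theta/s}.$$
Thus \eqref{equ-5.9} becomes
$$f(\tau)\ls\tfrac12f(2\tau)+C|\tau|^q,\qquad q:=\frac{1+\theta/s}j<1 .$$
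It is here that $j\gs2$ is used. Apply this inequality to $\tau,2\tau,\dots,2^{J-1}\tau$, where $\tau_0<2^J|\tau|\ls2\tau_0$. We obtain
\begin{equation}\label{equ-5.12}
f(\tau)\ls2^{-J}f(2^J\tau)+C|\tau|^q\sum_{l\gs0}2^{-l(1-q)}\ls C|\tau|^q .
\end{equation}

(iii) \emph{General elements.} Let $h\in G_j$, $|h|\ls\rho$ and $\epsilon\ls\rho^{2jN}$. We can write $h=\big(\prod_We^{\tau_WW}\big)c$, where $W$ runs over the above basis, $|\tau_W|\ls C\rho^j$, $c\in G_{j+1}$ and $|c|\ls C\rho$. If $|\tau_W|\gs\rho^{2j}$, then \eqref{equ-5.12} applies and gives $\cN(e^{\tau_WW})\ls C\rho^{1+\theta/s}$. Otherwise, \eqref{equ-5.4} gives $\cN(e^{\tau_WW})\ls C\rho^2$. Finally, $\cN(c)\ls C\rho^{1+\gamma}$ by induction. By \eqref{equ-5.8}, we get \eqref{equ-5.10} for $j$, with exponents $\theta/s$ and $2jN$.
\end{proof}

\section{Lipschitz continuity}

\subsection{Comparison of two consecutive scales}
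The mean value inequality \eqref{equ-5.5} involves $hx$, whereas the estimates of Sect.~5 involve $xh$. The next proposition connects the two. It is essential that the supremum in \eqref{equ-6.2} has coefficient exactly one.

\begin{proposition}\label{prop-6.1}
There are $\gamma_2\in(0,\frac12]$ and $N_2\gs2/\gamma_0$ with the following property. Let $0<r\ls1$ and $\epsilon\ls r^{N_2}$, and let $(X,v)$ be an $\epsilon$-solution that is Lipschitz down to scale $r$. Then
\begin{equation}\label{equ-6.1}
F(e,h)\ls Cr^{1+\gamma_2}\qquad\text{for all }h\in G_2\text{ with }|h|\ls r,
\end{equation}
and, for $i=1,\dots,m$,
\begin{equation}\label{equ-6.2}
\frac{F(e,e^{rZ_i})}r\ls\sup_{y\in B_1}\frac{F(y,ye^{2rZ_i})}{2r}+Cr^{\gamma_2}.
\end{equation}
\end{proposition}

\begin{proof}
We assume $\epsilon\ls r^N$, and increase $N$ finitely many times during the proof. Since $F$ is bounded, we may assume that $r$, and the number $\rho$ below, are small.

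(i) \emph{Rescaling.} For $x\in B_2$ and $r\ls R\ls\frac12$, consider the map
$$v':B_8\to(Y,d_Y/R),\qquad v'(z):=v(x\,\delta_Rz),$$
together with the pull-backs $X_i'$ of the fields $RX_i$ under $z\mapsto x\,\delta_Rz$. Then $\|X'_i-Z_i\|_{C^2(B_8)}\ls CR^{1-s}\epsilon$, and \eqref{equ-3.2} is preserved. The two-point function $F'$ of $v'$ satisfies $F'\ls d_G+d_G^\alpha+\epsilon/R$, because $r\ls R$. So $(X',v')$ is an $\epsilon'$-solution, Lipschitz down to scale $1$, with $\epsilon'=Cr^{N-s}$. By taking $N$ large, we make $\epsilon'$ smaller than any prescribed power of $r$. In particular, Lemma \ref{lem-5.2} and Theorem \ref{thm-5.3} apply to $v'$ at all scales in $[r,1]$, and $(\epsilon')^{\kappa_0}\ls r^2$.

For $2\ls j\ls s+1$, consider the following statement.
\begin{itemize}
\item[$(\mathrm P_j)$] There is $\gamma\in(0,\frac12]$ such that, for $N$ large, $F(x,xh)\ls C\rho^{1+\gamma}$ whenever $x\in B_{j/s}$, $h\in G_j$, $|h|\ls\rho$ and $r\ls\rho\ls1$.
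\end{itemize}
The statement $(\mathrm P_{s+1})$ is trivial.

(ii) \emph{Exchanging left and right translations.} Let $1\ls j\ls s$, and assume $(\mathrm P_{j+1})$ with exponent $\gamma$. Let $x\in B_{j/s}$, $h\in G_j$, $|h|\ls\rho$ and $\rho\gs r$. Put
$$\theta=\gamma/4,\qquad R=\rho^{1-\theta},\qquad h'=\delta_{1/R}h,$$
so that $|h'|\ls\rho^\theta$. Define $v'$ as in (i). For $z\in B_1$, we have
$$h'z=zh'c,\qquad c:=(h')^{-1}z^{-1}h'z\in G_{j+1},\qquad|c|\ls4 .$$
The point $x\,\delta_R(zh')$ lies in $B_{(j+1)/s}$, since $R$ is small. Apply $(\mathrm P_{j+1})$ at this point to the element $\delta_Rc$, with $4R$ in place of $\rho$. By \eqref{equ-5.11},
$$R\,F'(zh',h'z)\ls CR^{1+\gamma}\ls C\rho^{1+\theta}.$$
Since $F(x,xh)=RF'(e,h')$, the mean value inequality \eqref{equ-5.5} for $v'$ yields
\begin{equation}\label{equ-6.3}
F(x,xh)\ls R\Big(\int k(z)F'(z,zh')^2\dd z\Big)^{1/2}+C\rho^{1+\theta}.
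\end{equation}

(iii) \emph{The layers $j\gs2$.} Here $h'\in G_2$. By Theorem \ref{thm-5.3} for $v'$, the first term on the right of \eqref{equ-6.3} is at most $CR\rho^{\theta(1+\gamma_1)}=C\rho^{1+\theta\gamma_1}$. Thus $(\mathrm P_{j+1})$ implies $(\mathrm P_j)$. By induction $(\mathrm P_2)$ holds, and it contains \eqref{equ-6.1}.

(iv) \emph{The first layer.} Since $(\mathrm P_2)$ holds, we may use \eqref{equ-6.3} with $j=1$, $x=e$, $\rho=r$ and $h=e^{rZ_i}$. Then $h'=e^{tZ_i}$ with $t=r^\theta$. Let $\beta'_{i,t}$ be the function $\beta_{i,t}$ of $v'$. For $z\in B_1$,
$$R\,F'(z,zh')\ls\tfrac R2F'\big(z,z(h')^2\big)+R\beta'_{i,t}(z)\ls\tfrac12\sup_{y\in B_1}F(y,ye^{2rZ_i})+R\beta'_{i,t}(z).$$
By Lemma \ref{lem-5.2}, $R\|\beta'_{i,t}\|_{L^2(B_1)}\ls Cr^{1+\theta\gamma_0}$. As $k$ is a bounded probability density, \eqref{equ-6.2} follows from \eqref{equ-6.3} and Minkowski's inequality.
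\end{proof}

\subsection{Proofs of the elliptic results}

\begin{proof}[Proof of Theorem \ref{thm-general}]
We return to the setting of Sect.~4, and use the continuous representative of $u$. Let $\tilde\Phi^i_t$ be the flow of $\tilde X_i$, and put
$$q(\xi,t):=\frac1t\max_{i}d_Y\big(u(\xi),u(\tilde\Phi^i_t\xi)\big).$$
Let $t_0>0$ be small; the finitely many conditions on it appear below. When $p=\frac12$, they involve only the lifting and $\Lambda$. Define
$$t_l=2^{-l}t_0,\qquad\varrho_0=R_0/4,\qquad\varrho_{l+1}=\varrho_l-t_l^{1/2},$$
so that $\varrho_l\gs R_0/8$ for all $l$. Put
$$L_l:=1+\sup\big\{q(\xi,t):\ \xi\in M_{\varrho_l},\ t_l\ls t\ls2t_l\big\}.$$
By Theorem \ref{thm-4.2}, each $L_l$ is finite, and
\begin{equation}\label{equ-6.4}
L_0\ls C(t_0,R_1)\Big(1+\inf_{P\in Y}\|d_Y(u,P)\|_{L^2(U_0)}\Big).
\end{equation}
Let $\nu=\gamma_0/(4N_2)\ls\frac18$. We claim that
\begin{equation}\label{equ-6.5}
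L_{l+1}\ls\big(1+Ct_l^{\nu\gamma_2}\big)L_l .
\end{equation}
Fix $\xi\in M_{\varrho_{l+1}}$ and $t\in[t_{l+1},t_l]$. Put
$$R=t^{1-\nu},\qquad r=t/R=t^\nu,\qquad\epsilon=r^{N_2}=t^{\gamma_0/4}.$$
Note that $R^{\gamma_0}\ls\epsilon^2$. All points used in (i)--(iii) below lie within distance $CR$ of $\xi$. They belong to $M_{\varrho_l}$, because $CR\ls t_l^{1/2}$ when $t_0$ is small.

(i) \emph{The modulus of continuity near $\xi$.} Consider an arc of an integral curve of $\tilde X_i$, of duration $\tau$. Prolong it by time $t_l$. The longer arc can be cut into pieces with durations in $[t_l,2t_l]$, and the added piece has duration $t_l$. Hence the images of the two original endpoints are at distance at most $L_l(\tau+2t_l)$. By Proposition \ref{prop-2.2}(4),
\begin{equation}\label{equ-6.6}
d_Y\big(u(\zeta),u(\zeta')\big)\ls CL_l\big(d(\zeta,\zeta')+t_l\big)
\end{equation}
for $\zeta,\zeta'\in\cB(\xi,9AR)$. In particular, $\omega(\zeta,4t)\ls CL_lt$ for $\zeta\in\cB(\xi,8AR)$. We use Theorem \ref{thm-4.2} with radius $4t$ when $d(\zeta,\zeta')\ls t$, and \eqref{equ-6.6} otherwise. This gives
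\begin{equation}\label{equ-6.7}
d_Y\big(u(\zeta),u(\zeta')\big)\ls CL_l\big(d(\zeta,\zeta')+t^{1-\alpha}d(\zeta,\zeta')^\alpha\big)\qquad\text{on }\cB(\xi,8AR).
\end{equation}

(ii) \emph{Passing to the group.} Let $v$ be as in Lemma \ref{lem-4.1}, with $\lambda=C_1L_lR$. If the constant $C_1\gs1$ is large, then \eqref{equ-6.7} and Proposition \ref{prop-2.2}(3) give
$$F(x,y)\ls d_G(x,y)+r^{1-\alpha}d_G(x,y)^\alpha+2R^{\gamma_0}\qquad\text{on }B_8\times B_8 .$$
When $p=1$, Theorem \ref{thm-4.2} gives $\varpi\ls C_uR^\alpha\ls C_u\epsilon^2$, with $C_u$ independent of $\xi$, $t$ and $l$. Hence, in both cases, $2R^{\gamma_0}\ls\epsilon$ and $C_0(R+\varpi)\ls\epsilon$ if $t_0$ is small. So $(X^{\xi,R},v)$ is an $\epsilon$-solution that is Lipschitz down to scale $r$, and Proposition \ref{prop-6.1} applies.

(iii) \emph{The gain.} By \eqref{equ-5.3} and $\epsilon^{\gamma_0}\ls r^2$, we may replace the flow of $Z_i$ in \eqref{equ-6.2} by the flow of $X_i^{\xi,R}$, with an additional error $Cr$. The chart $\Psi_{\xi,R}$ conjugates the latter flow at time $r$ to $\tilde\Phi^i_t$. Multiplying \eqref{equ-6.2} by $\lambda/R=C_1L_l$, we obtain
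$$q(\xi,t)\ls\sup_{\zeta\in\cB(\xi,AR)}q(\zeta,2t)+CL_lr^{\gamma_2}\ls L_l-1+CL_lt_l^{\nu\gamma_2}.$$
This proves \eqref{equ-6.5}.

(iv) \emph{Conclusion.} By \eqref{equ-6.5}, $\sup_lL_l\ls CL_0$. The proof of \eqref{equ-6.6} applies, for every $l$, to all $\zeta,\zeta'$ in a fixed small neighborhood of $\xi_0$. Letting $l\to\infty$, we see that $u$ is $CL_0$-Lipschitz for $d$ in that neighborhood.

The continuous representative does not depend on $z$, so it defines a representative on $\Omega$ near $x_0$. Let $x,y$ be distinct points close to $x_0$. A horizontal curve from $x$ to $y$ of length at most $2d_X(x,y)$ lifts, with the same controls, to a curve from $(x,0)$ to a point $(y,z)$. Therefore
$$d_Y\big(u(x),u(y)\big)\ls CL_0\,d_X(x,y).$$
This proves the local Lipschitz continuity. When $p=\frac12$, the neighborhood of $x_0$ and the constant in \eqref{equ-6.4} are independent of $u$ and $Y$. On this neighborhood we then also have $d_Y(u,P)\ls C(1+\|d_Y(u,P)\|_{L^2(U_0)})$ for every $P$. Covering $K$ by finitely many such neighborhoods, with $U_0\subset U$, gives \eqref{equ-1.4}.
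\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
By Corollary \ref{coro-3.2}, Theorem \ref{thm-general} applies with $\Lambda=0$ and $p=\frac12$. The map $u$ is also harmonic into $(Y,\lambda d_Y)$ for every $\lambda>0$. Apply \eqref{equ-1.4} in this space, divide by $\lambda$, and let $\lambda\to\infty$. This gives \eqref{equ-1.2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-Liouville}]
Left translations and dilations preserve harmonicity. Hence \eqref{equ-1.2} gives
$$\Lip(u|_{B_R})\ls\frac CR\Big(\fint_{B_{2R}}d_Y^2\big(u,u(e)\big)\dd x\Big)^{1/2}\qquad\text{for all }R>0 .$$
Letting $R\to\infty$, we see that $u$ is constant in the first case, and globally Lipschitz in the second.

In the second case, we may assume that $u$ is $1$-Lipschitz and that $G$ is not abelian, so that $Q\gs4$. Fix $x\in G$ and $h\in[G,G]\setminus\{e\}$. For $R>|h|$, consider the map $z\mapsto u(x\,\delta_Rz)$ into $(Y,d_Y/R)$, together with the fields $Z_i$. It is an $\epsilon$-solution for every $\epsilon\in(0,1]$, and it is Lipschitz down to every scale. By \eqref{equ-6.1} with $r=|h|/R$,
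$$d_Y\big(u(x),u(xh)\big)\ls CR\,(|h|/R)^{1+\gamma_2}.$$
The right-hand side tends to $0$ as $R\to\infty$.
\end{proof}

\section{Heat flows and $CAT(\kappa)$ targets}

\subsection{Lipschitz continuity of the heat flow in space-time}
Let $\mu(\Omega)<\infty$, and let $D(u,v)=\|d_Y(u,v)\|_{L^2(\Omega)}$.

\begin{defn}\label{def-7.1}
A \emph{weak solution of the harmonic map heat flow} is a curve $(0,\infty)\ni t\mapsto u^t\in W^{1,2}_X(\Omega,Y)$ that is locally Lipschitz for $D$ and satisfies
\begin{equation}\label{equ-7.1}
D^2(\bar u,u^t)-D^2(\bar u,u^{t-h})\ls h\big(E[\bar u]-E[u^t]\big)
\end{equation}
for all $0<h<t$ and all $\bar u\in W^{1,2}_X(\Omega,Y)$ that agree with $u^t$ outside a compact set.
\end{defn}

The energy $E$ is convex and lower semicontinuous on the $CAT(0)$ space $L^2(\Omega,Y)$, by \eqref{equ-2.3} and Lemma \ref{lem-2.1}. So Mayer's theory provides the gradient flow of $E/2$, with fixed or with free boundary values. It has the above properties by \cite[Theorem 2.9 and Lemma 2.37]{May98}. Constant maps, and time translates of weak solutions, are weak solutions.

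The next lemma and its proof follow \cite[Lemma 3.3 and Theorem 3.4]{ZZ26}.

\begin{lemma}\label{lem-7.2}
Let $u,v$ be weak solutions, and put $w^t=d_Y^2(u^t,v^t)$. For every $t>0$ and every nonnegative $\varphi\in C^\infty_c(\Omega)$,
\begin{equation}\label{equ-7.2}
\limsup_{h\to0^+}\int\varphi\,\frac{w^t-w^{t-h}}h\dd\mu\ls\int w^t\Delta_X\varphi\dd\mu-2\sum_i\int\varphi\big(|X_iu^t|-|X_iv^t|\big)^2\dd\mu .
\end{equation}
In particular, $(\Delta_X-\partial_t)w\gs0$ in the sense of distributions.
\end{lemma}

\begin{proof}
Write $u,v,w$ for the values at time $t$, and $u',v',w'$ for those at time $t-h$. Let $u_\lambda,v_\lambda$ be as in Lemma \ref{lem-3.1}. By \eqref{equ-2.2},
$$\lambda\big(w+d_Y^2(u,u')-d_Y^2(v,u')\big)\ls d_Y^2(u,u')+d_Y^2(u_\lambda,u)-d_Y^2(u_\lambda,u').$$
Add the same inequality with $u$ and $v$ exchanged. By \eqref{equ-2.4}, the sum of the left-hand sides is at least $\lambda(w-w')$. We integrate, and use \eqref{equ-7.1} and the Lipschitz continuity for $D$:
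$$\int\lambda(w-w')\dd\mu\ls O(h^2)+h\big(E[u_\lambda]+E[v_\lambda]-E[u]-E[v]\big).$$
Take $\lambda=\tau\varphi$, insert \eqref{equ-3.1}, and divide by $\tau h$. Letting first $h\to0^+$ and then $\tau\to0^+$ gives \eqref{equ-7.2}. The last assertion follows because $t\mapsto w^t$ is locally Lipschitz in $L^1(\Omega)$.
\end{proof}

We recall the local boundedness of subsolutions, in a form that needs only integrability.

\begin{lemma}\label{lem-7.3}
Let $\mathcal Q'\Subset\mathcal Q\Subset\Omega\times(0,\infty)$ be open. If $0\ls w\in L^1(\mathcal Q)$ and $(\Delta_X-\partial_t)w\gs0$, then $\|w\|_{L^\infty(\mathcal Q')}\ls C\|w\|_{L^1(\mathcal Q)}$, where $C$ does not depend on $w$.
\end{lemma}

\begin{proof}
Let $H_t$ be the Dirichlet heat semigroup of $\Delta_X$ on $\Omega$. It preserves positivity and contracts $L^1$. For $0\ls f\in C_c^\infty(\mathcal Q')$, put $\psi(\cdot,t)=\int_t^\infty H_{\tau-t}f(\cdot,\tau)\dd\tau\gs0$. Then $(\Delta_X+\partial_t)\psi=-f$ and $\|\psi\|_{L^1(\mathcal Q)}\ls C\|f\|_{L^1}$.

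The operator $\Delta_X+\partial_t$ is hypoelliptic \cite{Hor67}. Hence $\psi$ is smooth, and by the closed graph theorem its $C^1$ norm on any fixed compact subset of $\mathcal Q\setminus\overline{\mathcal Q'}$ is at most $C\|f\|_{L^1}$. Let $0\ls\chi\in C_c^\infty(\mathcal Q)$ be equal to $1$ near $\overline{\mathcal Q'}$. Testing the inequality for $w$ with $\chi\psi$ gives $\iint wf\ls C\|f\|_{L^1}\|w\|_{L^1(\mathcal Q)}$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
Fix a connected open set $U\Subset\Omega$ and an interval $I\Subset(0,\infty)$. Apply Lemmas \ref{lem-7.2} and \ref{lem-7.3} to $u^t$ and $v^t=u^{t+h}$. Since $\|w^t\|_{L^1}\ls Ch^2$ locally in $t$, there is a constant $L$ such that, for each small $h>0$,
\begin{equation}\label{equ-7.3}
d_Y(u^{t+h},u^t)\ls Lh\quad\text{a.e.\ in }U
\end{equation}
for a.e.\ $t$ in a neighborhood of $\bar I$. By the continuity of $t\mapsto u^t$ in $L^2$, this holds for every such $t$.

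Now fix $t\in I$, and apply \eqref{equ-7.2} with $v\equiv P$. By \eqref{equ-7.3}, we have $w^t-w^{t-h}\gs-Lh\big(2d_Y(u^t,P)+Lh\big)$ in $U$. Hence
$$\Delta_Xd_Y^2(u^t,P)\gs2e_{u^t}-2L\,d_Y(u^t,P)\qquad\text{in }U.$$
By Theorem \ref{thm-general} with $p=\frac12$, the map $u^t$ has a locally Lipschitz representative in $U$. By \eqref{equ-1.4}, its local Lipschitz constants are bounded uniformly for $t\in I$. For these representatives \eqref{equ-7.3} holds at every point, and the theorem follows.
\end{proof}

\subsection{Targets with curvature bounded above}

\begin{proof}[Proof of Corollary \ref{coro-kappa}]
We may take $\kappa=1$. The statement is local and $u$ is continuous. So we may assume that $u$ takes values in a closed convex ball $Y'$ of radius at most $\frac12$, which is a $CAT(1)$ space. By Berestovskii's theorem \cite[Theorem II.3.14]{BH99}, the Euclidean cone over $Y'$ is $CAT(0)$. Its distance restricts on $Y'$ to $\hat d=2\sin(d_Y/2)$. By Lemma \ref{lem-2.1}, a continuous map into $Y'$ has the same energy density for $\hat d$ as for $d_Y$. It therefore suffices to verify \eqref{equ-1.3} for $\hat d$, with $p=1$.

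Fix $P\in Y'$, and put $\rho=d_Y(u,P)\ls1$. For $\lambda\in C_c^\infty(\Omega)$ with $0\ls\lambda\ls1$, let $u_\lambda(x)$ be the point of the geodesic $Pu(x)$ at distance $\rho_\lambda=(1-\lambda)\rho$ from $P$. Put $b=\sin\rho_\lambda/\sin\rho$, extended continuously to $\{\rho=0\}$. If $\theta$ is the angle at $P$ of the spherical comparison triangle of $P,u(x),u(y)$, then
$$\hat d^{\,2}\big(u(x),u(y)\big)=4\sin^2\frac{\rho(x)-\rho(y)}2+4\sin\rho(x)\sin\rho(y)\sin^2\frac\theta2 .$$
By the $CAT(1)$ inequality, $\hat d^{\,2}(u_\lambda(x),u_\lambda(y))$ is at most the same expression with $\rho_\lambda$ in place of $\rho$. Take $y=\Phi_t^ix$ and use Lemma \ref{lem-2.1}. With $|X\rho|^2=\sum(X_i\rho)^2\ls e_u$, we get
$$e_{u_\lambda}\ls|X\rho_\lambda|^2+b^2\big(e_u-|X\rho|^2\big).$$
Now let $\lambda=\tau\varphi$, so that $b^2=1-2\tau\varphi\rho\cot\rho+O(\tau^2)$. The minimality of $u$ gives, as $\tau\to0^+$,
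$$\Delta_X\rho^2\gs2|X\rho|^2+2\rho\cot\rho\,\big(e_u-|X\rho|^2\big)\gs(2-C\rho^2)e_u .$$
Finally, $\hat d^{\,2}(u,P)=f(\rho^2)$, where $f(\sigma)=2-2\cos\sqrt\sigma$ is smooth and increasing on $[0,1]$, with $f'(0)=1$. By the chain rule,
$$\Delta_X\hat d^{\,2}(u,P)\gs f'(\rho^2)(2-C\rho^2)e_u+4f''(\rho^2)\rho^2|X\rho|^2\gs2e_u-C\,e_u\,\hat d(u,P).$$
Thus Theorem \ref{thm-general} applies to $u$ as a map into the cone. Since $\hat d$ and $d_Y$ are comparable on $Y'$, the map $u$ is locally Lipschitz.
\end{proof}

\end{document}
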